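\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\sa}{\mathrm{sa}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Cheeger inequalities for quantum Markov chains]{Frustration index and
Cheeger inequalities for quantum Markov chains at finite temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Cheeger's inequality for quantum Markov chains with an arbitrary
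faithful stationary state. If a channel satisfies detailed balance with respect
to any monotone inner product, for example the KMS inner product, then its
spectral gap $\gamma$ and a Cheeger constant $h$ defined by projections satisfy
$\gamma\le h\le C\sqrt\gamma$. The constant $C$ is absolute, the exponent is
optimal, and the result holds on von Neumann algebras of any type. It extends the
conductance bound for unital channels of Hastings and of Temme, Kastoryano,
Ruskai, Wolf and Verstraete. The proof rests on a frustration index, which
measures how far a projection is from commuting with the state, and on a coarea
inequality that controls it together with the boundary. As applications, we show
that a small gap always produces a metastable conditioned state, and we bound
mixing times of channels without detailed balance.

\smallskip
\noindent\textsc{Keywords:} Cheeger's inequality; frustration index; quantum
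channel; detailed balance; coarea inequality; Gibbs sampler; mixing time.
\end{abstract}

\maketitle

\section{Introduction}

Cheeger's inequality says that a small spectral gap is always caused by a set
with small boundary. It originated in Riemannian geometry \cite{Cheeger} and was
carried over to graphs \cite{AM,Dodziuk} and to reversible Markov chains
\cite{LS88,SJ}, where it is a basic tool for estimating mixing times. Its scope
has kept growing. There are versions for higher eigenvalues \cite{LOT,Li}, for
connection Laplacians \cite{BSS} and for magnetic Laplacians \cite{LLPP}.

In quantum probability, a Markov chain is replaced by a channel and a set by a
projection. When the stationary state is the normalized trace, Cheeger's
inequality was proved by Hastings \cite{Hastings} and by Temme, Kastoryano,
Ruskai, Wolf and Verstraete \cite{TKRWV}. In this case one can round an
eigenvector to one of its spectral projections, as Connes did for finite von
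Neumann algebras \cite{Connes}. The paper \cite{TKRWV} develops detailed balance
for a general stationary state, with one condition for each monotone metric, but
its conductance bound is confined to the tracial case. Physically, this is the
case of infinite temperature.

The case left open is the one needed for thermalization. The quantum Gibbs
samplers of \cite{CKG,DLL} satisfy KMS detailed balance with respect to a Gibbs
state at finite temperature. Gamarnik, Kiani and Zlokapa \cite{GKZ} and
Rakovszky, Placke, Breuckmann and Khemani \cite{RPBK} showed that suitable
bottlenecks force such dynamics to mix slowly. This corresponds to the easy half
of Cheeger's inequality. For the special class of Davies generators, one can
compare the gap with that of an embedded classical chain \cite{Temme,BGSSSV}, but
the comparison depends on the spectrum of the Hamiltonian. We are not aware of an
earlier dimension-free form of the hard half for a general stationary state.

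In this paper we prove it. For a channel with a faithful stationary state, we
define a Cheeger constant $h$ as an infimum over projections (Definition
\ref{def:h}). Under any of the detailed balance conditions of \cite{TKRWV}, we
show that the spectral gap $\gamma$ satisfies
\[
  \gamma\le h\le C\sqrt\gamma
\]
(Theorem \ref{thm:main}). The constant $C$ depends neither on the dimension, nor
on the state, nor on the choice of the detailed balance condition. The theorem
holds on every von Neumann algebra with a faithful normal state, so it also
extends the inequality of Lawler and Sokal \cite{LS88} to the noncommutative
setting.

Our approach has an analogue in the work of Lange, Liu, Peyerimhoff and Post \cite{LLPP}.
For a magnetic Laplacian, a set has two defects: its boundary, and its
\emph{frustration index}, which measures how far it is from being compatible with
the magnetic phases. Their Cheeger inequality comes from a coarea inequality
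that controls both defects at once. A nontracial state also carries phases,
namely those of its modular group, and a projection need not be compatible with
them. Borrowing their term, we give each projection a frustration index (Definition
\ref{def:iota}) and prove a coarea inequality for frustration and boundary
together (Lemma \ref{lem:coarea}). The two Cheeger constants differ. In \cite{LLPP} the
frustration is added to the boundary. Here the resulting constant is not bounded
by any positive power of the gap (Proposition \ref{pro:example}), and the
frustration has to be subtracted from the volume instead.

The main difficulty is that frustration may cancel almost all of the volume. We
show that such a projection is never close to extremal for a functional measured
against the power $3/4$ of the volume (Lemma \ref{lem:key}). For the other
projections, we take level sets at a random threshold and use the concavity of
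this power. That device is due to Lov\'asz and Simonovits \cite{LoSi} and, in the
form of evolving sets, to Morris and Peres \cite{MP}. We apply it to a weight
that mixes volume and frustration (Proposition \ref{pro:contraction}).

\medskip
Section \ref{sec:notation} fixes the notation and collects the facts that we use
about states and channels. Section \ref{sec:cheeger} introduces the frustration
index and the Cheeger constant. Cheeger's inequality is proved in Section
\ref{sec:proof}. Section \ref{sec:appl} contains the applications to metastable
states, mixing times and Lindbladians.

\section{Notation and basic spectral theory}\label{sec:notation}

Throughout, $\M\neq\C1$ is a von Neumann algebra with a faithful normal state
$\varphi$. It acts on the GNS Hilbert space $H$, with cyclic and separating
vector $\Omega$, so that $\varphi(x)=(\Omega,x\Omega)$. We write $\M_\sa$ for the
self-adjoint part, $\|\cdot\|_\infty$ for the operator norm, and $p^\perp=1-p$
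for a projection $p$. The modular conjugation $J$ and the modular operator
$\Delta$ satisfy
\[
  J\M J=\M',\qquad J\Delta J=\Delta^{-1},\qquad
  \Delta^{1/2}x\Omega=Jx^*\Omega,\qquad \Delta^{it}\M\Delta^{-it}=\M .
\]
Moreover, every positive normal functional on the commutant $\M'$ has the form
$\omega_\zeta=(\zeta,\cdot\,\zeta)$ with $\zeta\in H$. See \cite{Takesaki} for
these facts.

The main example is $\M=M_n(\C)$ with $\varphi(x)=\Tr(\sigma x)$, where $\sigma$
is an invertible density matrix. Then $H=M_n(\C)$ with the Hilbert--Schmidt inner
product, $\Omega=\sigma^{1/2}$, $J\xi=\xi^*$ and
$\Delta\xi=\sigma\xi\sigma^{-1}$. The algebra $\M$ acts by left multiplication
and $\M'$ by right multiplication.

Fix an operator monotone function $f:(0,\infty)\to(0,\infty)$ with $f(1)=1$ and
$f(t)=tf(1/t)$. Every such function satisfies \cite{KA}
\begin{equation}\label{eq:means}
  \frac{2t}{1+t}\le f(t)\le\frac{1+t}{2}.
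\end{equation}
The associated \emph{monotone inner product} on $\M_\sa$ is
\[
  \langle x,y\rangle_f:=\big(f(\Delta)^{1/2}x\Omega,\,f(\Delta)^{1/2}y\Omega\big).
\]
It is real by the symmetry of $f$. For $x\in\M_\sa$ we have
$\|\Delta^{1/2}x\Omega\|=\|x\Omega\|$, and therefore
\begin{equation}\label{eq:basic}
  \langle x,1\rangle_f=\varphi(x),\qquad \|x\|_f^2\le\varphi(x^2).
\end{equation}
We put $\Var(x):=\|x-\varphi(x)1\|_f^2=\|x\|_f^2-\varphi(x)^2$.

The choice $f(t)=\sqrt t$ gives the \emph{KMS inner product}, which we mark by a
subscript $K$:
\begin{equation}\label{eq:KMS}
  \langle x,y\rangle_K=(\Omega,xJyJ\Omega).
\end{equation}
For matrices this is $\Tr(\sigma^{1/2}x\sigma^{1/2}y)$. It is nonnegative when
$x,y\ge0$. By \eqref{eq:means} we have $t\le f(t)(1+t)/2$. The Cauchy--Schwarz
inequality for the spectral measure of $\Delta$ at $(x-\varphi(x)1)\Omega$ then
gives
\begin{equation}\label{eq:compare}
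  \Var_K(x)^2\le\Var(x)\,\varphi(x^2).
\end{equation}

\begin{Def}
A \emph{channel} is a normal unital completely positive map $T:\M\to\M$ with
$\varphi\circ T=\varphi$. It is \emph{reversible}, or satisfies \emph{detailed
balance}, if $\langle Tx,y\rangle_f=\langle x,Ty\rangle_f$ for all
$x,y\in\M_\sa$.
\end{Def}

We work in the Heisenberg picture, so a state $\psi$ evolves to $\psi\circ T$.
The unital channels of \cite{Hastings,TKRWV} are those for which $\varphi$ is the
normalized trace. By Petz's monotonicity theorem \cite{Petz85,Petz96}, every
channel satisfies
\begin{equation}\label{eq:petz}
  \|Tx\|_f\le\|x\|_f\qquad\text{for all }x\in\M_\sa .
\end{equation}
Hence the \emph{Dirichlet form} $\E(x):=\langle x,x-Tx\rangle_f$ is unchanged
when a scalar is added to $x$, and $0\le\E(x)\le2\Var(x)$. The \emph{spectral
gap} of a reversible channel is
\[
  \gamma:=\inf_{x\in\M_\sa\setminus\R1}\frac{\E(x)}{\Var(x)} .
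\]
For matrices, $1-\gamma$ is the second largest eigenvalue of $T$. We will also
use the \emph{lazy channel} $S:=\frac12(I+T)$.

\section{Frustration index and the Cheeger constant}\label{sec:cheeger}

We regard a projection $p\in\M$ as a set of volume $\varphi(p)$. For matrices, in
an eigenbasis of $\sigma$, the modular group multiplies the entry $p_{ij}$ by the
phase $\sigma_i^{it}\sigma_j^{-it}$. This has the form of a switching, or gauge
transformation. The projections that it fixes are those commuting with $\sigma$,
and they play the part of the balanced sets of \cite{LLPP}.

\begin{Def}\label{def:iota}
The \emph{frustration index} of a projection $p$ is
\[
  \iota(p):=\varphi(p)-\|p\|_f^2 .
\]
\end{Def}

By \eqref{eq:basic} it is nonnegative, and it vanishes if $p$ is fixed by the
modular group. For matrices and the KMS inner product, it is the Wigner--Yanase
skew information \cite{WY}:
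\begin{equation}\label{eq:skew}
  \iota(p)=\frac12\big\|[\sigma^{1/2},p]\big\|_{HS}^2
  =\frac12\sum_{i,j}|p_{ij}|^2\big(\sqrt{\sigma_i}-\sqrt{\sigma_j}\big)^2 .
\end{equation}
In general,
\begin{equation}\label{eq:var}
  \Var(p)=\varphi(p)\varphi(p^\perp)-\iota(p).
\end{equation}
The two terms can nearly cancel. For example, let $\sigma$ have eigenvalues $s$
and $1-s$, and let $p$ be the projection onto the sum of two orthonormal
eigenvectors. Then $\varphi(p)=\frac12$, while
$\Var_K(p)=\frac12\sqrt{s(1-s)}$ tends to zero with $s$.

There are two natural measures of the boundary of $p$. One is $\E(p)$. The other
is the \emph{flow}
\begin{equation}\label{eq:flow}
  \Q(p):=\frac12\Big(\varphi\big(pT(p^\perp)p\big)
     +\varphi\big(p^\perp T(p)p^\perp\big)\Big)
  =\varphi(p)-\re\varphi\big(pT(p)\big).
\end{equation}
The second expression follows by expanding the first and using
$\varphi\circ T=\varphi$. If we prepare $\varphi$, measure $p$, apply the channel
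and measure $p$ again, then the two outcomes differ with probability $2\Q(p)$.
The Cauchy--Schwarz inequality gives $0\le\Q(p)\le2\varphi(p)$. Our Cheeger
constant requires both boundary measures to be small.

\begin{Def}\label{def:h}
The \emph{Cheeger constant} of a channel is
\[
  h:=\inf_{p\neq0,1}\frac{\E(p)+\Q(p)}{\varphi(p)\varphi(p^\perp)-\iota(p)}
   =\inf_{p\neq0,1}\frac{\E(p)+\Q(p)}{\Var(p)},
\]
where $p$ runs over the projections of $\M$.
\end{Def}

The quotient is the same for $p$ and $p^\perp$, so we may assume
$\varphi(p)\le\frac12$. If $\varphi$ is a trace, then $\iota=0$ and
$\E(p)=\Q(p)=\varphi(p^\perp T(p))$. In that case $h$ lies between two and four
times the usual conductance of a Markov chain, or the edge expansion of a unital
channel.

A literal transcription of the constant of \cite{LLPP} would be, in the KMS case,
\[
  \widehat h:=\inf_{0<\varphi(p)\le1/2}\frac{\iota(p)+\E(p)}{\varphi(p)}
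  =\inf_{0<\varphi(p)\le1/2}\frac{\langle p^\perp,Tp\rangle_K}{\varphi(p)} .
\]
The last expression is also the literal transcription of the classical
conductance. It admits no Cheeger inequality.

\begin{Pro}\label{pro:example}
For every $a>0$ there is a family of KMS reversible channels on a fixed matrix
algebra for which $\gamma\to0$ and $\widehat h/\gamma^a\to\infty$.
\end{Pro}

\begin{proof}
Fix an integer $n>2/a$. Let $A$ be the adjacency matrix of the path with vertices
$0,\dots,n$, and let $\epsilon_0,\dots,\epsilon_n$ be the standard basis of
$\C^{n+1}$. Put $r=\epsilon_n\epsilon_n^*$ and $E(x)=rxr+r^\perp xr^\perp$. For
$\beta>0$ let $\sigma=e^{-\beta A}/\Tr e^{-\beta A}$ and
$\widetilde\sigma=E(\sigma)$, and define
\[
  T(x)=\widetilde\sigma^{-1/2}E\big(\sigma^{1/2}x\sigma^{1/2}\big)
       \widetilde\sigma^{-1/2}.
\]
This is the generalized conditional expectation of \cite{AC}. It is unital and
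completely positive. Since $Tx$ is block diagonal,
\[
  \langle y,Tx\rangle_K=\Tr\Big(E\big(\sigma^{1/2}y\sigma^{1/2}\big)\,
  \widetilde\sigma^{-1/2}E\big(\sigma^{1/2}x\sigma^{1/2}\big)
  \widetilde\sigma^{-1/2}\Big),
\]
which is symmetric in $x$ and $y$. So $T$ is a reversible channel. We let
$\beta\to0$ with $n$ fixed.

Write $e^{-\beta A}=1+X$ and $E(e^{-\beta A})=1+\widetilde X$. The $(i,j)$
entries of $X$ and $\widetilde X$ are $O(\beta^{\max\{1,|i-j|\}})$, and they agree
unless $i=n$ or $j=n$. Each entry of $(X^k-\widetilde X^k)\epsilon_0$ is thus a
sum over sequences of indices that start at $0$ and visit $n$, and is
$O(\beta^n)$. In the binomial series for the square root, the terms with
$k\ge n$ contribute $O(\beta^n)$ in total. Hence
\[
  \sigma^{1/2}\epsilon_0=\widetilde\sigma^{1/2}\epsilon_0+O(\beta^n).
\]
For $p=\epsilon_0\epsilon_0^*$, the matrix
$\widetilde\sigma^{1/2}p\,\widetilde\sigma^{1/2}$ is block diagonal, so
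$Tp=p+O(\beta^n)$. As $\Var(p)\to n/(n+1)^2$, we get $\gamma=O(\beta^n)$.

It remains to show that $\liminf\beta^{-2}\widehat h>0$. Otherwise there are
projections $p_\beta\neq0,1$ with $\iota(p_\beta)+\E(p_\beta)=o(\beta^2)$ along a
sequence. We may assume that they converge to a projection $p_*\ne0,1$. Since
\[
  \sigma^{1/2}=(n+1)^{-1/2}\big(1-\beta A/2+O(\beta^2)\big),
\]
formula \eqref{eq:skew} shows that $p_*$ commutes with $A$. Since $T\to E$, we
also have $E(p_*)=p_*$, so $p_*$ commutes with $r$. But $\epsilon_n$ is a cyclic
vector for $A$, so only scalars commute with both $A$ and $r$. This is a
contradiction.
\end{proof}

\section{Cheeger's inequality}\label{sec:proof}

This section is devoted to our main result.

\begin{Thm}\label{thm:main}
There is an absolute constant $C$ such that, for all $\M$, $\varphi$ and $f$ as
in Section \ref{sec:notation}, every reversible channel satisfies
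\begin{equation}\label{eq:main}
  \gamma\le h\le C\sqrt\gamma .
\end{equation}
\end{Thm}

The preparations that follow hold for every channel. Reversibility enters only in
the final step. Fix
\[
  \delta:=10^{-18},
\]
and call a projection $p$ \emph{admissible} if $0<\varphi(p)\le\frac12$ and
$\Var(p)\ge\delta\varphi(p)$. By \eqref{eq:var}, a projection of volume at most
$\frac12$ fails to be admissible when frustration cancels almost all of its
volume.

We first show that such a projection acts on $\Omega$ almost like an operator
from the range of $p^\perp$ to the range of $p$. The argument is a variant of
Douglas' factorization lemma \cite{Douglas}, close to the smoothing lemma of
Datta and Renner \cite{DR}.

\begin{Lem}\label{lem:switch}
Let $p$ be a projection with $\varphi(p)\le\frac12$. Then there is $g\in\M$ with
\[
  g=pgp^\perp,\qquad \|g\|_\infty\le\sqrt2,\qquad
  \|(p-g)\Omega\|^2\le\tfrac92\Var_K(p).
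\]
\end{Lem}

\begin{proof}
Put $V=\Var_K(p)$. Every $b\in\M'$ with $0\le b\le1$ has the form $b=JaJ$ with
$a\in\M$ and $0\le a\le1$. We have $\Var_K(a)\le\varphi(a^2)\le\varphi(a)$. By
\eqref{eq:KMS} and the Cauchy--Schwarz inequality,
\[
  \omega_{p\Omega}(b)=\langle p,a\rangle_K
  \le\varphi(p)\varphi(a)+\sqrt{V\varphi(a)}
  \le\tfrac23\varphi(a)+\tfrac32V .
\]
Since $\varphi(a)=\omega_{p\Omega}(b)+\omega_{p^\perp\Omega}(b)$, this says
\[
  \big(\omega_{p\Omega}-2\omega_{p^\perp\Omega}\big)(b)\le\tfrac92V .
\]
So the positive part of the functional
$\omega_{p\Omega}-2\omega_{p^\perp\Omega}$ on $\M'$ has norm at most $\frac92V$.
Write it as $\omega_\zeta$, where $\|\zeta\|^2\le\frac92V$. Then
\[
  \|bp\Omega\|^2\le\|\sqrt2\,bp^\perp\Omega\|^2+\|b\zeta\|^2
  \qquad\text{for all }b\in\M'.
\]
Therefore $(\sqrt2\,bp^\perp\Omega,\,b\zeta)\mapsto bp\Omega$ defines a
contraction on a closed $\M'$-invariant subspace of $H\oplus H$. Extend it by
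zero on the orthogonal complement. The extension commutes with the action of
$\M'$, so its two components are contractions $a_1,a_2\in\M''=\M$. Taking $b=1$
gives $p\Omega=\sqrt2\,a_1p^\perp\Omega+a_2\zeta$. We apply $p$ to this identity
and set $g=\sqrt2\,pa_1p^\perp$.
\end{proof}

For $a\ge0$ in $\M$ and $t>0$, the \emph{level set} $a_t$ is the spectral
projection of $a$ for the interval $(t,\infty)$. Thus
$a=\int_0^{\|a\|_\infty}a_t\,dt$. A functional is called Hermitian if it is real
on $\M_\sa$. The next lemma is the heart of the proof.

\begin{Lem}\label{lem:key}
Let $\rho$ be a normal Hermitian functional on $\M$ such that
$|\rho(q)|\le\varphi(q)^{3/4}$ for all projections $q$. If $p$ is a projection
with $0<\varphi(p)\le\frac12$ that is not admissible, then
\[
  |\rho(p)|\le0.96\,\varphi(p)^{3/4}.
\]
\end{Lem}

\begin{proof}
For $a\ge0$, H\"older's inequality gives
\[
  |\rho(a)|\le\int_0^{\|a\|_\infty}\varphi(a_t)^{3/4}\,dt
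  \le\|a\|_\infty^{1/4}\varphi(a)^{3/4}.
\]
In other words,
\begin{equation}\label{eq:square}
  |\rho(y^*y)|\le\|y\|_\infty^{1/2}\,\|y\Omega\|^{3/2}
  \qquad\text{for all }y\in\M .
\end{equation}

Put $v=\varphi(p)$ and $s=10^{-4}$. By \eqref{eq:compare} we have
$\Var_K(p)\le\sqrt\delta\,v$. Take $g$ from Lemma \ref{lem:switch} and set
\[
  z=p-g,\qquad w=p+g=2p-z .
\]
Then $\|z\Omega\|\le s\sqrt v$ and $\|w\Omega\|\le(2+s)\sqrt v$. Since $gp=0$, we
have $zz^*=ww^*=p+gg^*$, so $\|z\|_\infty=\|w\|_\infty\le\sqrt3$. The point is
that $w$ acts on $\Omega$ almost like $2p$, but has smaller norm.

The elements $y_\pm=sp\pm z$ satisfy $\|y_\pm\|_\infty\le2$ and
$\|y_\pm\Omega\|\le2s\sqrt v$. Since $pz=z$, we have
$y_+^*y_+-y_-^*y_-=2s(z+z^*)$. So \eqref{eq:square} yields
\[
  |\rho(z+z^*)|\le\frac{2\sqrt2\,(2s)^{3/2}}{2s}\,v^{3/4}=4s^{1/2}v^{3/4}.
\]
Finally, $4p=w^*w+2(z+z^*)-z^*z$. Applying \eqref{eq:square} to $w$ and $z$, we
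obtain
\[
  4|\rho(p)|\le\Big(3^{1/4}(2+s)^{3/2}+8s^{1/2}+3^{1/4}s^{3/2}\Big)v^{3/4}
  \le3.84\,v^{3/4}. \qedhere
\]
\end{proof}

Next we average over the level sets of $Sp$. In view of \eqref{eq:var},
inequality \eqref{eq:coarea3} below is the one that keeps track of their
frustration.

\begin{Lem}[Coarea inequality]\label{lem:coarea}
Let $p\neq0$ be a projection. Put $v=\varphi(p)$, $e=Sp$ and
$\theta=\varphi(e-e^2)$. Then
\begin{align}
  \Q(p)&\le2\theta,\label{eq:coarea1}\\
  \int_0^1\varphi(e_t)^{3/4}\,dt&\le
     v^{3/4}\Big(1-\frac3{128}\frac{\theta^2}{v^2}\Big),\label{eq:coarea2}\\
  \int_0^1\Var(e_t)\,dt&\le\Var(p)-\frac12\E(p)+\theta.\label{eq:coarea3}
\end{align}
\end{Lem}

\begin{proof}
Since $0\le Tp\le1$, we have $\varphi((Tp)^2)\le v$. By \eqref{eq:flow},
\[
  \varphi(e^2)=\tfrac14\Big(v+2\re\varphi\big(pT(p)\big)
   +\varphi\big((Tp)^2\big)\Big)\le v-\tfrac12\Q(p),
\]
which is \eqref{eq:coarea1}.

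Put $y(t)=\varphi(e_t)/v$. From $e=\int_0^1e_t\,dt$ and
$e^2=\int_0^12t\,e_t\,dt$ we get $\int_0^1y\,dt=1$ and
\[
  \frac\theta v=\int_0^1(1-2t)(y-1)\,dt\le\int_0^1|y-1|\,dt
  =2\int_0^1(1-y)_+\,dt .
\]
By Taylor's formula on $[0,1]$ and concavity on $[1,\infty)$,
\[
  y^{3/4}\le1+\tfrac34(y-1)-\tfrac3{32}(1-y)_+^2\qquad\text{for all }y\ge0 .
\]
Integrating and using $\int_0^1(1-y)_+^2\,dt\ge(\theta/2v)^2$, we obtain
\eqref{eq:coarea2}.

The variance is a quadratic form and $e$ is the average of the $e_t$. Moreover,
$\int_0^1(e_t-e)^2\,dt=e-e^2$. Hence, by \eqref{eq:basic},
\[
  \int_0^1\Var(e_t)\,dt=\Var(e)+\int_0^1\Var(e_t-e)\,dt\le\Var(e)+\theta .
\]
By \eqref{eq:petz},
\[
  \Var(e)=\tfrac14\Big(\Var(p)+2\big(\Var(p)-\E(p)\big)+\Var(Tp)\Big)
  \le\Var(p)-\tfrac12\E(p).
\]
This proves \eqref{eq:coarea3}.
\end{proof}

We now combine the last two lemmas. Put $m(p):=\min\{\varphi(p),\varphi(p^\perp)\}$.
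For $u\in\M_\sa$ with $\varphi(u)=0$, consider the normal Hermitian functional
$\rho_u(x):=(\Omega,xJuJ\Omega)$. It satisfies $\rho_u(1)=0$ and
$|\rho_u(a)|\le\|u\|_\infty\varphi(a)$ for $a\ge0$. Consequently,
\begin{equation}\label{eq:rhou}
  |\rho_u(p)|\le\|u\|_\infty\,m(p)\qquad\text{for all projections }p .
\end{equation}
If $u\neq0$, then $\sup_{p\ne0,1}|\rho_u(p)|/m(p)^{3/4}$ is finite and positive.
Lemma \ref{lem:key}, applied to a multiple of $\rho_u$, shows that a projection
of volume at most $\frac12$ which nearly attains this supremum is admissible. So
admissible projections exist, and we may define
\[
  h_0:=\inf_{p\text{ admissible}}\frac{\E(p)+\Q(p)}{\varphi(p)} .
\]
Directly from the definitions,
\begin{equation}\label{eq:h0}
  \delta h\le h_0\le4 .
\end{equation}

Let $\kappa=\sqrt\delta/128$ and $\varepsilon=\kappa h_0$, so that
$\varepsilon\le0.01$. We give each projection the weight
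\[
  N(p):=m(p)^{3/4}+\varepsilon\Var(p)^{3/4}.
\]
Note that $N(p)=N(p^\perp)$ and $m(p)^{3/4}\le N(p)\le1.01\,m(p)^{3/4}\le1$. For
a normal Hermitian functional $\rho$ with $\rho(1)=0$, put
\[
  \|\rho\|_N:=\sup_{p\neq0,1}\frac{|\rho(p)|}{N(p)} .
\]

\begin{Pro}\label{pro:contraction}
Let $c_0=\kappa/12$. For every channel and every normal Hermitian functional
$\rho$ with $\rho(1)=0$ and $\|\rho\|_N<\infty$,
\[
  \|\rho\circ S\|_N\le(1-c_0h_0^2)\,\|\rho\|_N .
\]
\end{Pro}

\begin{proof}
We may assume $\|\rho\|_N=1$. For every projection $q$,
\begin{equation}\label{eq:layer}
  |\rho(Sq)|\le\int_0^1N\big((Sq)_t\big)\,dt .
\end{equation}
Let $p$ be a projection with $0<v:=\varphi(p)\le\frac12$. It suffices to show
that $|\rho(Sp)|\le(1-c_0h_0^2)N(p)$.

Suppose first that $p$ is not admissible. By \eqref{eq:layer} and
\eqref{eq:coarea2}, we have $|\rho(Sq)|\le1.01\,\varphi(q)^{3/4}$ for all
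projections $q$. Lemma \ref{lem:key}, applied to $(\rho\circ S)/1.01$, gives
\[
  |\rho(Sp)|\le0.97\,v^{3/4}\le(1-c_0h_0^2)N(p).
\]

Now let $p$ be admissible, so that $V:=\Var(p)$ lies in $[\delta v,v]$. In the
notation of Lemma \ref{lem:coarea}, put $a=\theta/v$ and $b=\E(p)/v$. By
\eqref{eq:coarea3} and the concavity of the power $3/4$,
\begin{align*}
  \int_0^1\Var(e_t)^{3/4}\,dt
  &\le V^{3/4}+\tfrac34V^{-1/4}\big(\theta-\tfrac12\E(p)\big)\\
  &\le V^{3/4}+v^{3/4}\big(\tfrac34\delta^{-1/4}a-\tfrac38b\big).
\end{align*}
Together with \eqref{eq:coarea2} and \eqref{eq:layer}, this gives
\[
  |\rho(Sp)|\le N(p)-v^{3/4}D,\qquad
  D:=\tfrac3{128}a^2-\tfrac34\varepsilon\delta^{-1/4}a+\tfrac38\varepsilon b .
\]
By the inequality of arithmetic and geometric means,
\[
  \tfrac34\varepsilon\delta^{-1/4}a
  \le\tfrac3{256}a^2+12\,\varepsilon^2\delta^{-1/2}
  =\tfrac3{256}a^2+\tfrac3{32}\kappa h_0^2 .
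\]
By \eqref{eq:coarea1} and the definition of $h_0$, we have $2a+b\ge h_0$. Hence
$a\ge h_0/4$ or $b\ge h_0/2$. Since $\kappa\le1/256$, in both cases
\[
  \tfrac3{256}a^2+\tfrac38\varepsilon b\ge\tfrac3{16}\kappa h_0^2 .
\]
Thus $D\ge\frac3{32}\kappa h_0^2$. As $N(p)\le1.01\,v^{3/4}$, we conclude that
$v^{3/4}D\ge c_0h_0^2N(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequality $\gamma\le h$ holds because $\Q\ge0$.

For the other inequality, let $L^2_0$ be the completion of
$\{x\in\M_\sa:\varphi(x)=0\}$ in the norm $\|\cdot\|_f$. By reversibility and
\eqref{eq:petz}, $S$ is a self-adjoint operator on $L_0^2$ with $0\le S\le I$,
and $\gamma=2(1-\|S\|)$.

We claim that there is a dense set of elements $x\in\M_\sa\cap L^2_0$ for which
$\langle x,\cdot\rangle_f=\rho_u$ on $\M_\sa$, with some $u\in\M_\sa$ satisfying
$\varphi(u)=0$. For the KMS inner product one takes $u=x$, and in finite
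dimension the claim is clear. In general, let $y\in\M_\sa$ with $\varphi(y)=0$,
and let $k\in C_c^\infty(\R)$ be real and even. Write
$k(s)=\int\check k(t)e^{ist}\,dt$, where $\check k$ is real and integrable, and
put
\[
  y_k:=\int_\R\check k(t)\,\Delta^{it}y\Delta^{-it}\,dt\in\M_\sa .
\]
Then $y_k\Omega=k(\log\Delta)y\Omega$ and $\varphi(y_k)=0$. As $k$ increases to
$1$, the elements $y_k$ converge to $y$ in $L_0^2$ by dominated convergence. The
function $\widetilde k(s)=k(s)e^{-s/2}f(e^s)$ is again smooth, compactly
supported, real and even, and
$\langle y_k,\cdot\rangle_f=\langle y_{\widetilde k},\cdot\rangle_K$. This proves
the claim.

Take such a pair $x,u$. By \eqref{eq:rhou} we have
$\|\rho_u\|_N\le\|u\|_\infty$. If $\rho(1)=0$, then integrating over the level
sets of $x+\|x\|_\infty1$ gives $|\rho(x)|\le2\|x\|_\infty\|\rho\|_N$. So
Proposition \ref{pro:contraction} yields
\[
  \langle x,S^jx\rangle_f=(\rho_u\circ S^j)(x)
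  \le2\|x\|_\infty\|u\|_\infty(1-c_0h_0^2)^j\qquad\text{for all }j\ge0 .
\]
Hence the spectral measure of $S$ at $x$ is supported in $[0,1-c_0h_0^2]$. By
density, $\|S\|\le1-c_0h_0^2$. With \eqref{eq:h0}, we arrive at
\[
  \gamma\ge2c_0h_0^2\ge2c_0\delta^2h^2 . \qedhere
\]
\end{proof}

\begin{Rmk}
The exponents in \eqref{eq:main} are optimal already for classical chains. For
the simple random walk on a cycle of length $n$, the gap is of order $n^{-2}$ and
$h$ is of order $n^{-1}$. For a chain with two states, $h=2\gamma$. The value of
$C$ given by the proof is very large, and we have not tried to optimize it. In
the tracial case the constants of \cite{Hastings,TKRWV} are much better.
\end{Rmk}

Dropping $\Q$ from the numerator of $h$ gives the following consequence. It says
that the variational problem for the gap can be restricted to projections at the
cost of a square root, exactly as for classical chains.

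\begin{Cor}\label{cor:proj}
Every reversible channel satisfies
\[
  \gamma\le\inf_{p\neq0,1}\frac{\E(p)}{\Var(p)}\le C\sqrt\gamma .
\]
\end{Cor}

\section{Application: Metastable states and mixing times}\label{sec:appl}

In this section $\M=M_n(\C)$ and $\varphi=\Tr(\sigma\,\cdot)$. The infimum
defining $h$ is then attained, by compactness. The norm of a functional is the
trace norm of its density.

\subsection{Slow relaxation produces a bottleneck}

For a projection $p\neq0$, let $\varphi_p(x):=\varphi(pxp)/\varphi(p)$. This is
the state with density $p\sigma p/\Tr(\sigma p)$, obtained by measuring $p$ in
equilibrium and conditioning on a positive outcome. States of this form are the
ones shown to be long-lived in the bottleneck theorem of \cite{RPBK}.

\begin{Lem}\label{lem:meta}
For every channel there is a projection $p$ with $0<\varphi(p)\le\frac12$ such
that
\[
  \varphi_p\big(T(p^\perp)\big)\le2h\qquad\text{and}\qquad
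  \|\varphi_p\circ T-\varphi_p\|\le2\sqrt{2h}.
\]
\end{Lem}

\begin{proof}
Let $p$ attain $h$, with $v=\varphi(p)\le\frac12$. Then
$\Q(p)\le h\Var(p)\le hv$, and the first inequality follows from \eqref{eq:flow}.

Take a Stinespring representation $T(x)=W^*\pi(x)W$, with $W$ an isometry. Put
$\xi_1=Wp\Omega$ and $\xi_2=\pi(p)W\Omega$. Both vectors have norm $\sqrt v$, and
$\|\xi_1-\xi_2\|^2=2\Q(p)$ by \eqref{eq:flow}. Moreover,
\[
  (\xi_1,\pi(x)\xi_1)=v\,\varphi_p(Tx),\qquad
  (\xi_2,\pi(x)\xi_2)=\varphi\big(T(pxp)\big)=v\,\varphi_p(x).
\]
Hence $v\|\varphi_p\circ T-\varphi_p\|\le2\sqrt v\,\|\xi_1-\xi_2\|\le2v\sqrt{2h}$.
\end{proof}

Combined with Theorem \ref{thm:main}, this shows that a small gap always comes
with a subspace that traps the dynamics.

\begin{Cor}
There is an absolute constant $C$ such that every reversible channel has a
projection $p$ with $0<\varphi(p)\le\frac12$ and
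\[
  \varphi_p\big(T(p^\perp)\big)\le C\gamma^{1/2},\qquad
  \|\varphi_p\circ T-\varphi_p\|\le C\gamma^{1/4}.
\]
\end{Cor}

\subsection{Channels without detailed balance}

Proposition \ref{pro:contraction} does not need reversibility, so it controls the
mixing of every lazy channel. Let $t_{\rm mix}$ be the least $j$ such that
$\|\psi\circ S^j-\varphi\|\le\frac12$ for all states $\psi$. Let $\sigma_{\min}$
be the least eigenvalue of $\sigma$.

\begin{Thm}
There is an absolute constant $C$ such that every channel with $h>0$ satisfies
\[
  \frac1{\sqrt{8h}}\le t_{\rm mix}\le\frac C{h^2}\log\frac4{\sigma_{\min}} .
\]
If $h=0$, then $t_{\rm mix}=\infty$.
\end{Thm}

\begin{proof}
Take $p$ from Lemma \ref{lem:meta}. Then
$\|\varphi_p-\varphi\|\ge2(1-\varphi(p))\ge1$ and
$\|\varphi_p\circ S^j-\varphi_p\|\le j\sqrt{2h}$. This gives the lower bound and
the last assertion.

For a state $\psi$, put $\rho=\psi-\varphi$. Every projection $q\neq0,1$
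satisfies $|\rho(q)|\le1$ and $m(q)\ge\sigma_{\min}$. So
$\|\rho\|_N\le\sigma_{\min}^{-3/4}$. Since $N\le1$, Proposition
\ref{pro:contraction} gives
\[
  \|\psi\circ S^j-\varphi\|=2\sup_q|\rho(S^jq)|
  \le2\sigma_{\min}^{-3/4}(1-c_0h_0^2)^j .
\]
The upper bound now follows from \eqref{eq:h0}.
\end{proof}

\subsection{Lindbladians}

Let $(e^{-tL})_{t\ge0}$ be a semigroup of reversible channels. The generator $L$
is then self-adjoint and nonnegative for $\langle\cdot,\cdot\rangle_f$. Let
$\Lambda$ be its largest eigenvalue, and put
\[
  \gamma_L:=\inf_{x\in\M_\sa\setminus\R1}\frac{\langle x,Lx\rangle_f}{\Var(x)},
  \qquad
  h_L:=\inf_{p\neq0,1}\frac{\langle p,Lp\rangle_f}{\Var(p)} .
\]

\begin{Cor}
There is an absolute constant $C$ such that
$\gamma_L\le h_L\le C\sqrt{\Lambda\gamma_L}$.
\end{Cor}

\begin{proof}
We may assume $\Lambda>0$. The reversible channel $T=e^{-L/\Lambda}$ satisfies
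$L/(2\Lambda)\le I-T\le L/\Lambda$ in the sense of quadratic forms. Now apply
Corollary \ref{cor:proj}.
\end{proof}

With $f(t)=\sqrt t$, this applies to Davies generators and to the Gibbs samplers
of \cite{CKG,DLL}, for every Hamiltonian and at every positive temperature. The
factor $\Lambda$ takes the place of the maximal degree in the Cheeger inequality
for graphs.

\end{document}
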